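\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,bm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newenvironment{proof}{\noindent{\bf Proof} }{\hfill$\blacksquare$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\rms}{\operatorname{rms}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Tensor Completion from $n\log n$ Random Entries in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that most tensors of fixed rank can be completed in polynomial time from the smallest possible number of randomly sampled entries. For an $n\times\cdots\times n$ tensor of order $k\geq3$, earlier efficient methods need about $n^{k/2}$ entries, and this has been widely regarded as a computational barrier. We prove that $(1+o(1))n\log n$ entries suffice under a nondegeneracy condition on the factors. The condition holds for Gaussian factors and for small random perturbations of arbitrary bounded factors. In these models the algorithm succeeds at the very sample that gives every slice as many entries as the rank, and no method can succeed earlier. The algorithm tolerates bounded noise. With Gaussian factors and Gaussian noise of any fixed variance, $n^{1+o(1)}$ entries give a consistent estimate. The idea is to read the magnitudes of the factors from the squared entries, and then to find their signs by linear algebra modulo two.
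\end{abstract}

\section{Introduction}

An incoherent $n\times n$ matrix of rank $r$ can be reconstructed efficiently from a small random set of its entries~\cite{CR}. Recht~\cite{Recht} and Gross~\cite{Gross} gave short proofs that order $rn\log^2n$ entries suffice. After improvements in~\cite{Chen,DingChen}, Hariri~\cite{Hariri} and Yan et al.~\cite{Yan} recently reached the optimal order $rn\log n$. For matrices, then, an efficient algorithm needs essentially no more data than an inefficient one.

For tensors the picture has been very different. A tensor of order $k$, side $n$ and fixed rank has $O(n)$ parameters, and Hamaguchi and Tanigawa~\cite{HT} showed that a generic one is determined by $(1+o(1))n\log n$ random entries. Their proof gives no efficient algorithm. The guarantees for alternating minimization~\cite{JainOh,LiuMoitra}, sums of squares~\cite{BM,PS}, spectral methods~\cite{MS,SZ} and gradient descent~\cite{XY,Cai} all require at least order $n^{k/2}$ entries. Barak and Moitra~\cite{BM} connected this exponent, for a noisy version of the problem, with the refutation of random parity equations. It has since been commonly taken as the limit for efficient completion from uniform samples.

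This paper shows that for most tensors of fixed rank there is no such gap. To state the result we need some notation and one definition. Let $\bm X_1,\dots,\bm X_k$ be real $n\times r$ \emph{factor matrices}. A \emph{vertex} $v=(\ell,i)$ names the $i$th row $\bm x_v$ of $\bm X_\ell$, and $\ell$ is its \emph{mode}. We identify an index $e=(i_1,\dots,i_k)$ with its $k$ vertices $(\ell,i_\ell)$. The \emph{slice} of $v$ consists of the indices that contain $v$. The tensor to be recovered is
\begin{equation}\label{eq:T}
T_e=\sum_{a=1}^r\prod_{v\in e}x_{va}.
\end{equation}

\begin{definition}
An $n\times r$ matrix is \emph{$B$-spread} if a uniformly chosen row $\bm x$ satisfies the following.
\begin{description}
\item[A0] $\E\|\bm x\|^8\leq B$.
\item[A1] $\E(\bm x^*\bm Q\bm x)^2\geq\|\bm Q\|_F^2/B$ for every symmetric matrix $\bm Q$.
\item[A2] $\P(|\ip{\bm\theta}{\bm x}|\leq\lambda)\leq B\lambda$ for every unit vector $\bm\theta$ and every $\lambda\geq n^{-1/3}$.
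\end{description}
\end{definition}
Here {\bf A0} is a weak form of incoherence. Condition {\bf A1} says that the rows do not all lie near one quadric cone, and {\bf A2} says that few of them lie near any hyperplane.

Indices are sampled one after another, uniformly and independently. For $v\in e$, let $\bm p_{e,v}\in\R^r$ be the entrywise product of the other $k-1$ rows of $e$, so that $T_e=\ip{\bm p_{e,v}}{\bm x_v}$. After $m$ samples, let $\bm P_v$ be the matrix whose rows are the vectors $\bm p_{e,v}$ for the sampled $e$ in the slice of $v$. With $\sigma_r$ denoting the $r$th singular value, put
\[
\gamma_m=\min\{1,\ \min_v\sigma_r(\bm P_v)\},\qquad \tau=\min\{m:\gamma_m>0\}.
\]
Before time $\tau$ some row can be moved along the kernel of $\bm P_v$. This changes the tensor and none of the observations, so completion is impossible. The main theorem says that at time $\tau$ it becomes possible in polynomial time.

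\begin{theorem}\label{thm:main}
Fix $k\geq3$ and $r\geq1$. There are a constant $C$ and an algorithm with the following property. Suppose that the factor matrices are $B$-spread, where $2\leq B\leq n^{1/C}$. With probability $1-o(1)$, the following holds for all
\[
m\geq\max\{\tau,\ B^Cn\}
\]
and all $t\geq1$. Given $B$, $t$ and the first $m$ sampled entries, the algorithm performs at most $n^Ct$ operations and returns a tensor $\widehat{\bm T}$ of rank at most $r$ with
\[
\max_e|\widehat T_e-T_e|\leq n^C2^{-t}/\gamma_m ,
\]
provided that the right side is at most $1$.

Moreover, for each fixed $\alpha>0$, with probability $1-o(1)$ we have $\tau>(1-\alpha)n\log n$, and $\gamma_m\geq n^{-C}$ for all $m\geq(1+\alpha)n\log n$.
\end{theorem}

For bounded $B$ the restriction $m\geq B^Cn$ is eventually void, and the sample size is $\tau=(1+o(1))n\log n$. The factors are deterministic and need not be orthogonal. They may coincide, so symmetric tensors are included. The next statement shows that the hypothesis is typical, even near an adversarially chosen tensor.

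\begin{corollary}\label{cor:smooth}
Start from arbitrary factor matrices with entries in $[-1,1]$, and add an independent $N(0,\sigma^2)$ variable to every entry, where $n^{-1/C}\leq\sigma\leq1$. With probability $1-o(1)$ the factors are $C\sigma^{-4}$-spread, $\tau$ is the first time at which every slice has been sampled $r$ times, and $\gamma_\tau\geq n^{-C}$. Hence, for fixed $\sigma$, the tensor is recovered to accuracy $\varepsilon\leq 1/2$ in $n^C\log(1/\varepsilon)$ operations from
\[
\tau=n\log n+(r-1)\,n\log\log n+O_{\P}(n)
\]
entries.
\end{corollary}

Standard Gaussian factors are the special case of zero centers and $\sigma=1$. The improvement also survives noise. Write $\rms$ for the root mean square of the entries of an array.

\begin{theorem}\label{thm:noise}
In the setting of Theorem~\ref{thm:main}, suppose that the observed values are entries of $\bm T+\bm N$. Here $\bm N$ is any tensor, fixed before the sampling, with $\max_e|N_e|\leq\zeta$, and $0<\zeta\leq B^{-2C}$. If $m\geq B^Cn+3n\log n$ and $n$ is large, then $n^C\log(1/\zeta)$ operations produce $\widehat{\bm T}$ such that $\rms(\widehat{\bm T}-\bm T)\leq B^C\zeta$ with probability at least $0.99$.
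\end{theorem}

\begin{corollary}\label{cor:gauss}
Fix $k\geq3$, $r\geq1$ and $\nu>0$. Let the factors have independent $N(0,1)$ entries and let $\bm N$ have independent $N(0,\nu^2)$ entries. For a constant $C=C(k,r,\nu)$ and large $n$, a polynomial time algorithm that sees
\[
n\exp\big(C(\log n)^{2/k}\big)=n^{1+o(1)}
\]
random entries of $\bm T+\bm N$ achieves $\rms(\widehat{\bm T}-\bm T)\leq C/\sqrt{\log n}$ with probability at least $0.98$.
\end{corollary}

Nearly linear sample sizes were previously available to efficient methods in special situations. One may choose the entries adaptively~\cite{KS} or by a correlated design~\cite{Wedge}, or be given vectors that correlate with the factors~\cite{YuXi}. In rank one, taking logarithms and signs makes the problem linear~\cite{SZ,GL}. To our knowledge, no polynomial time method was known to complete a tensor of rank two with centered Gaussian factors from $n^{k/2-c}$ uniform samples, for any $c>0$. Our results do not conflict with~\cite{BM}. The noise allowed there may reverse the signs of a constant fraction of the entries of a rank one sign tensor, and ours may not.

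The idea is easiest to see for $T_{ijl}=\sum_ax_{ia}y_{ja}z_{la}$. Averaging over $l$ would give a matrix completion problem, but for centered factors the average nearly vanishes. The average of the \emph{squares} $T_{ijl}^2$ does not. It is a matrix of bounded rank whose column space contains each vector $(x_{ia}^2)_i$, so a matrix method estimates the magnitudes of the factors. An observed entry is then a signed sum of $r$ approximately known numbers, and usually only one choice of signs matches it. This gives a linear equation modulo two for each of the $r$ components. The difficulty is that one false equation can ruin Gaussian elimination, while at this sample size some estimated magnitudes will be wrong. A screening test removes all of the wrong ones.

Several ingredients come from earlier work. Elimination modulo two is the known method in rank one. Collapsing a tensor to a matrix appears in~\cite{YuXi}, and passing to low order marginals is a standard tool for planted constraint problems~\cite{FPV}. Algebraic methods are known to beat sums of squares in other noiseless problems~\cite{ZSWB}. We sample with replacement in independent batches as in~\cite{Gross,Recht}, follow a spectral estimate by local descent as in~\cite{KMO}, and prune to a core as in~\cite{AK}. Section~\ref{sec:signs} contains the new argument, which yields a coarse estimate of the factors. Section~\ref{sec:proof} makes that estimate exact.

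\section{Preliminaries and notation}

Vectors and matrices are bold, $\|\cdot\|$ is the Euclidean or spectral norm, $*$ is the transpose, and $\circ$ is the entrywise product. The set of all $kn$ vertices is $V$. For an array of rows $z=(\bm z_v)$ we write $\|z\|^2=\sum_v\|\bm z_v\|^2$. The product of the rows of $e$ is $\bm z_e$, and $T_e(z)$ and $\bm p_{e,v}(z)$ are defined as before with $z$ in place of $x$. Note that $|T_e(z)|\leq\prod_{v\in e}\|\bm z_v\|$. We use the following telescoping bound freely. If two entrywise products of at most $k$ vectors have factors of norm at most $L\geq1$, and corresponding factors differ by at most $\eta$, then the products differ by at most $kL^{k-1}\eta$. Operations are counted in real arithmetic, and a singular value decomposition is charged polynomial time.

The letter $C$ denotes a constant that depends only on $k$ and $r$ and may change from line to line. We write $a\ll b$ if $a\leq(b/B)^C$ for a sufficiently large $C$, and when we \emph{choose} $a\ll b$ we take equality. Every small parameter will thus be a fixed power of $1/B$. Since $B\leq n^{1/C}$, all of them may be assumed to exceed $1/n$.

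We treat the exact and noisy problems together. The observed values are $Y_e=T_e+N_e$ with $|N_e|\leq\zeta\leq B^{-C_0}$. Put
\[
d=\big\lceil\max\{\tfrac1{100}\log n,\ B^{C_0}\}\big\rceil\leq\sqrt n .
\]
The constant $C_0$ is chosen last, so that $1/d$ and $\zeta$ are $\ll$ every other small parameter. The first $6dn$ samples are split into six \emph{batches} of size $dn$. When a batch is used, we condition on the earlier ones. The abbreviation \emph{whp} means with probability $1-o(1)$, uniformly over the admissible tensors.

A \emph{rescaling} of $x$ permutes the $r$ components and multiplies column $a$ of $\bm X_\ell$ by $c_{\ell a}$, where $\prod_\ell c_{\ell a}=1$ and $B^{-C}\leq|c_{\ell a}|\leq B^C$. It preserves $\bm T$, leaves the factors $B^C$-spread, and changes $\gamma_m$ by a factor of at most $B^C$.

By {\bf A0}, and {\bf A2} with $\lambda=1/(2B)$,
\begin{equation}\label{eq:gram}
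(8B^2)^{-1}\bm I\preceq\bm\Sigma_\ell:=n^{-1}\bm X_\ell^*\bm X_\ell\preceq B\bm I .
\end{equation}
By the Schur product theorem, an entrywise product of at most $k$ of the $\bm\Sigma_\ell$ has its eigenvalues in $[B^{-C},B^C]$. Condition {\bf A2} also passes to products.

\begin{lemma}\label{lem:ball}
Let $\bm p$ be the entrywise product of independent uniformly chosen rows from a nonempty set of distinct modes. For $\bm\theta\neq0$ and $\lambda\geq1/n$,
\[
\P\big(|\ip{\bm\theta}{\bm p}|\leq\lambda\|\bm\theta\|\big)\leq CB\lambda^{1/k}.
\]
\end{lemma}
\begin{proof}
Let $\lambda_1=(\sqrt r\lambda)^{1/k}\geq n^{-1/3}$. We may assume $\lambda_1\leq1$. Pick $a$ with $|\theta_a|\geq\|\bm\theta\|/\sqrt r$. Except with probability $(k-1)B\lambda_1$, every row but the last has its $a$th coordinate above $\lambda_1$ in absolute value. The product $\bm\theta'$ of $\bm\theta$ with these rows then has norm at least $\lambda_1^{k-1}\|\bm\theta\|/\sqrt r$. Apply {\bf A2} to $\bm\theta'/\|\bm\theta'\|$ and the last row.
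\end{proof}

The matrix Bernstein inequality loses a logarithm that we cannot afford when $d$ is a small multiple of $\log n$. We use instead a theorem of Bandeira and van Handel~\cite[Theorem 3.1]{BvH}. If an $n\times n$ matrix $\bm Z$ has independent centered Gaussian entries with variances $b_{ij}^2$, then
\begin{equation}\label{eq:bvh}
\E\|\bm Z\|\leq C\Big(\max_i\Big(\sum_jb_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_ib_{ij}^2\Big)^{1/2}+\sqrt{\log n}\,\max_{i,j}|b_{ij}|\Big).
\end{equation}

\begin{lemma}\label{lem:spec}
Let $f$ be a function of the index with $|f|\leq M$, and fix two distinct modes. Let $A_{ij}$ be $1/d$ times the sum of $f(e)$ over those samples in a batch whose coordinates in these modes are $i$ and $j$. Then $n\E A_{ij}$ is the average of $f$ over all indices with these two coordinates, and whp $\|\bm A-\E\bm A\|\leq Md^{-1/4}$.
\end{lemma}
\begin{proof}
The formula for the mean is immediate. Take $M=1$. By Gaussian symmetrization, $d\,\E\|\bm A-\E\bm A\|\leq\sqrt{2\pi}\,\E\|\bm Z\|$, where $\bm Z$ is formed like $d\bm A$ with each term multiplied by an independent standard Gaussian. Given the samples, $\bm Z$ has independent entries, and $b_{ij}^2$ is at most the number of samples in cell $(i,j)$. The largest row or column count has mean $O(d+\log n)=O(d)$, by the Chernoff bound. Some cell has $q$ or more samples with probability at most $n^2(d/n)^q\leq n^{2-q/2}$, so the largest cell count has bounded mean. Now~\eqref{eq:bvh} gives $\E\|\bm A-\E\bm A\|\leq Cd^{-1/2}$. Markov's inequality finishes the proof.
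\end{proof}

\section{Magnitudes and Signs}\label{sec:signs}

The first lemma finds the entrywise absolute values $|\bm x_v|$ for most vertices, up to a short list of alternatives.

\begin{lemma}\label{lem:mag}
Let $0<\eta<1$ and suppose $1/d,\zeta\ll\eta$. From one batch one can compute a list of at most $(B/\eta)^C$ nonnegative arrays $u=(\bm u_v)_{v\in V}$. Whp one of them satisfies $\|\bm u_v-|\bm x_v|\|\leq\eta$ for all but $\eta n$ vertices.
\end{lemma}
\begin{proof}
We treat mode $1$, using mode $2$ as a partner. The other modes are handled in the same way. Write $\bm x_i$ and $\bm y_j$ for the rows in these two modes, and let $\bm S=\bm\Sigma_3\circ\cdots\circ\bm\Sigma_k$. The average of $T_e^2$ over the last $k-2$ coordinates is
\[
K_{ij}=\sum_{b,c=1}^rS_{bc}\,x_{ib}x_{ic}\,y_{jb}y_{jc}.
\]
The matrix $\bm K$ has rank at most $R=r(r+1)/2$.

Choose $\xi\ll\eta$, put $M=B^{k/2}/\xi$, and form the matrix $\bm A$ of Lemma~\ref{lem:spec} with $f(e)=\min\{Y_e^2,M\}$. We have $|f(e)-T_e^2|\leq2\sqrt M\zeta+T_e^4/M$, and the mean of $T_e^8$ is at most $B^k$. Bounding the spectral norm of $\E\bm A-\bm K/n$ by its Frobenius norm, we get whp
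\[
\|\bm A-\bm K/n\|\leq Md^{-1/4}+2\sqrt M\zeta+\xi\leq2\xi .
\]
Let $\bm\Pi$ project onto the top $R$ left singular vectors of $\bm A$. Since $\sigma_{R+1}(\bm A)\leq2\xi$, it follows that $\|(\bm I-\bm\Pi)\bm K/n\|\leq4\xi$.

Fix a component $a$. By {\bf A1}, the map $\bm Q\mapsto n^{-1}\sum_j(\bm y_j^*\bm Q\bm y_j)\bm y_j\bm y_j^*$ on symmetric matrices has all eigenvalues at least $1/B$. Let $\bm Q$ be the preimage of the matrix with a single $1$ in position $(a,a)$, and put $w_j=\bm y_j^*\bm Q\bm y_j$. Then $\rms(\bm w)^2=Q_{aa}\leq B$ and
\[
n^{-1}(\bm K\bm w)_i=S_{aa}\,x_{ia}^2 .
\]
By~\eqref{eq:gram}, $S_{aa}\geq B^{-C}$. So the vector $(x_{ia}^2)_i$, whose rms is at most $B$, lies within rms distance $B^C\xi$ of the range of $\bm\Pi$.

Take a $\xi$-net of size $(B/\xi)^C$ for the rms ball of radius $B$ in this range. The list consists of all ways of choosing a net point $\bm q$ for each of the $kr$ columns and setting $u_{ia}=\sqrt{\max\{q_i,0\}}$. Because $(u_{ia}-|x_{ia}|)^2\leq|q_i-x_{ia}^2|$, the best choice has $\sum_v\|\bm u_v-|\bm x_v|\|^2\leq B^C\xi n\leq\eta^3n$. The claim follows from Markov's inequality.
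\end{proof}

The exceptional vertices must now be removed without a single miss. Averaging cannot do this from $\frac1{100}\log n$ samples per slice. We use instead that a wrong row has only a tiny chance of predicting an entry. The lemma is needed twice, once with unknown signs and once with known signs. So let $\mathcal S$ be either the group $\{\pm1\}^r$ or the trivial group $\{\bm1\}$, and for an array $u$ put
\[
\err(v)=\min_{\bm s\in\mathcal S}\|\bm s\circ\bm u_v-\bm x_v\| .
\]

\begin{lemma}[Screening]\label{lem:screen}
Given $0<\epsilon,\Delta<1$, choose $1/L\ll\epsilon$ and then $\eta\ll\Delta/L$. Suppose that $1/d,\zeta\leq\eta$, and that $\err(v)\leq\eta$ for all but $\eta n$ vertices. From $u$ and a new batch one can compute $W\subseteq V$ such that whp $|V\setminus W|\leq\epsilon n$ and \emph{every} $v\in W$ satisfies $\|\bm u_v\|\leq L$ and $\err(v)\leq\Delta$.
\end{lemma}
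\begin{proof}
Say that $e$ \emph{fits} if $|Y_e-\ip{\bm s}{\bm u_e}|\leq\sqrt\eta$ for some $\bm s\in\mathcal S$. Let $W$ consist of the vertices with $\|\bm u_v\|\leq L$ that lie in at least $d/2$ fitting samples of the batch.

Put $\rho=e^{-500}\epsilon$. Call $v$ \emph{good} if $\err(v)\leq\eta$ and $\|\bm x_v\|\leq L-1$. By {\bf A0}, all but $\rho n$ vertices are good. So a random index in any slice has all of its other vertices good with probability at least $1-\rho$.

An index whose vertices are all good fits, because $\zeta+CL^k\eta\leq\sqrt\eta$. The number of fitting samples through a good vertex is therefore binomial with mean at least $0.99d$, and it is below $d/2$ with probability at most $e^{-d/10}$. By Markov's inequality, whp at most $\epsilon n/2$ good vertices are rejected.

Now suppose that $\|\bm u_v\|\leq L$ and $\err(v)>\Delta$. Let $e\ni v$ fit and have all of its other vertices good. Replace their rows by the true ones and absorb their signs into $\bm s$. For some $\bm s\in\mathcal S$ this gives
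\[
|\ip{\bm x_v-\bm s\circ\bm u_v}{\bm p_{e,v}}|\leq\sqrt\eta+\zeta+CL^k\eta\leq2\sqrt\eta .
\]
Each of the at most $2^r$ vectors $\bm x_v-\bm s\circ\bm u_v$ has norm above $\Delta$. By Lemma~\ref{lem:ball}, this happens for at most a fraction $CB(\sqrt\eta/\Delta)^{1/k}\leq\rho$ of the slice. The number of fitting samples through $v$ is thus binomial with mean at most $2\rho d$. It reaches $d/2$ with probability at most $(4e\rho)^{d/2}\leq n^{-2}$. A union bound excludes all such $v$.
\end{proof}

We can now recover the signs. The following theorem is the step for which earlier methods need $n^{k/2}$ entries.

\begin{theorem}\label{thm:coarse}
Let $0<\delta<1$ and suppose $1/d,\zeta\ll\delta$. From four batches one can compute an array $\hat x$ such that whp $\|\hat x-x\|\leq\delta\sqrt n$ after a rescaling of $x$. The bounds on the rescaling do not depend on $\delta$.
\end{theorem}
\begin{proof}
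Choose in order $\epsilon\ll\delta$, then $L$ as in Lemma~\ref{lem:screen}, then $\beta\ll\epsilon$ and $\Delta\ll\beta/L$, and then $\eta$ as in Lemma~\ref{lem:screen}. Use the first batch to form the list of Lemma~\ref{lem:mag}. For each $u$ on the list, do the following.
\begin{enumerate}
\item Screen $u$ with the second batch and $\mathcal S=\{\pm1\}^r$, obtaining $W$.
\item Call an index $e\subseteq W$ \emph{decodable} if exactly one $\bm s\in\{\pm1\}^r$ satisfies $|Y_e-\ip{\bm s}{\bm u_e}|\leq\beta$. Denote this $\bm s$ by $\bm s(e)$.
\item Find $\bm\chi_v\in\{\pm1\}^r$, $v\in V$, such that $\bm\chi_e=\bm s(e)$ for every decodable $e$ in the third batch. These are $r$ systems of linear equations modulo two. Discard $u$ if they are inconsistent.
\item Form the candidate $\hat{\bm x}_v=\bm\chi_v\circ\bm u_v$ for $v\in W$, and $\hat{\bm x}_v=0$ otherwise. Discard it if the mean of $\|\hat{\bm x}_v\|^8$ over some mode exceeds $2^8B$.
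\end{enumerate}
Return the candidate with the least average of $\min\{1,|Y_e-T_e(\hat x)|\}$ over the fourth batch.

Consider the array $u$ promised by Lemma~\ref{lem:mag}. Whp every $v\in W$ has $\|\bm u_v-|\bm x_v|\|\leq\Delta$ and $\|\bm u_v\|\leq L$. Let $\bm s_v$ be the sign vector of $\bm x_v$, with the sign of zero taken to be $1$, and let $\bm s_e$ be the product of these over $e$. For $e\subseteq W$ we have $\|\bm u_e-|\bm x_e|\|\leq\beta/(2\sqrt r)$. Since $T_e=\ip{\bm s_e}{|\bm x_e|}$ and $\zeta\leq\beta/2$, the true pattern $\bm s_e$ passes the test in step 2. Hence $\bm s(e)=\bm s_e$ for every decodable $e$. All the equations in step 3 are true, and the system is consistent.

If a second pattern $\bm s$ also passes, then $|\ip{\bm1-\bm s\circ\bm s_e}{\bm x_e}|\leq2\beta$, and $\bm1-\bm s\circ\bm s_e$ is one of the $2^r-1$ nonzero vectors in $\{0,2\}^r$. By Lemma~\ref{lem:ball}, this occurs for at most a fraction $CB\beta^{1/k}\leq\epsilon$ of all indices. At most a fraction $\epsilon$ of the indices leave $W$. So at least a fraction $1-2\epsilon$ are decodable.

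A fixed array $\chi$ with $\bm\chi_e\neq\bm s(e)$ at more than $\epsilon n^k$ decodable indices solves the sampled equations with probability at most $e^{-\epsilon dn}$. There are only $2^{krn}$ arrays. So whp every solution has $\bm\chi_e=\bm s(e)$, and hence $|Y_e-T_e(\hat x)|\leq\beta$, on a fraction $1-3\epsilon$ of all indices. This candidate survives step 4 because $\|\hat{\bm x}_v\|\leq\|\bm x_v\|+1$. Its mean loss over all indices is at most $4\epsilon$.

By Hoeffding's inequality and a union bound over the list, whp the fourth batch estimates the mean loss of every candidate to within $\epsilon$. For the returned candidate, $D_e=|T_e(\hat x)-T_e|$ therefore satisfies $\E\min\{1,D_e\}\leq7\epsilon$ when $e$ is uniform. Step 4 and {\bf A0} give $\E D_e^4\leq B^C$. Thus
\[
\E D_e^2\leq\E\min\{1,D_e\}+\big(\P(D_e>1)\,\E D_e^4\big)^{1/2}\leq B^C\sqrt\epsilon .
\]
Lemma~\ref{lem:unique} in the Appendix converts this bound on the tensors into the stated bound on the factors.
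\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to pass from a coarse estimate to an exact one. We first recover most rows to arbitrary accuracy by a descent method. The remaining rows are then found from small linear systems. Theorem~\ref{thm:noise} is proved along the way.

\begin{proposition}\label{prop:core}
Let $\omega\ll1$ and suppose $1/d,\zeta\ll\omega$. From the six batches one can compute $H\subseteq V$ and rows $\hat{\bm x}_v$, $v\in H$, such that whp, after a rescaling of $x$, the following hold.
\begin{enumerate}
\item $|V\setminus H|\leq n/200$.
\item $\|\hat{\bm x}_v\|\leq B^C$ and $\|\hat{\bm x}_v-\bm x_v\|\leq\omega$ for all $v\in H$.
\item For every $t\geq1$, a further $n^Ct$ operations give rows $\bm z_v$, $v\in H$, with $\|\bm z_v-\hat{\bm x}_v\|\leq\omega$ and
\[
\sum_{v\in H}\|\bm z_v-\bm x_v\|^2\leq B^Cn(2^{-t}+\zeta)^2 .
\]
\end{enumerate}
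The constants $C$ here and in the rescaling do not depend on $\omega$.
\end{proposition}

\begin{proof}
\emph{Screening.} Apply Theorem~\ref{thm:coarse} with a $\delta$ given below, and rescale $x$. Replace $B$ by a fixed power so that the factors are again $B$-spread. Choose $\epsilon\ll1$ and $\Delta\ll\omega$, let $L$ and $\eta$ be as in Lemma~\ref{lem:screen}, and take $\delta=\eta^{3/2}$. Note that $L$ is a power of $B$ that does not depend on $\omega$. By Markov's inequality, Lemma~\ref{lem:screen} applies to $u=\hat x$ with $\mathcal S=\{\bm1\}$. It gives a set $W$ from the fifth batch.

Reset $\hat{\bm x}_v=0$ outside $W$. By {\bf A0} and the Cauchy--Schwarz inequality, $\|\hat x-x\|^2/n\leq k\Delta^2+\sqrt{kB\epsilon}$. So the factor matrices of $\hat x$, divided by $\sqrt n$, have singular values in $[B^{-C},B^C]$. Write $\hat{\bm p}_{e,v}=\bm p_{e,v}(\hat x)$, and for an array $h$ define
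\begin{equation}\label{eq:J}
J_eh=\sum_{v\in e}\ip{\hat{\bm p}_{e,v}}{\bm h_v},\qquad
(\Gamma h)_{\ell a}=\frac1{\sqrt n}\sum_{v\text{ in mode }\ell}\hat x_{va}h_{va}\quad(2\leq\ell\leq k,\ 1\leq a\leq r).
\end{equation}
Here $J_e$ is the derivative of $T_e$ at $\hat x$, and $\Gamma$ serves to fix the scaling of the columns. Lemma~\ref{lem:jac} in the Appendix shows that, for some $\mu=B^{-C}$ and uniform $e$,
\begin{equation}\label{eq:pop}
n\,\E(J_eh)^2+\|\Gamma h\|^2\geq\mu\|h\|^2 .
\end{equation}

\emph{Pruning.} In the rest of this proof, samples and sums over $e$ refer to the sixth batch. Choose $\kappa\ll\mu/L$ and put $q=\lceil\kappa^2n\rceil$. For $v\in W$ let $\bm G_v=d^{-1}\sum_{e\ni v}\hat{\bm p}_{e,v}\hat{\bm p}_{e,v}^*$, whose mean is computable from $\hat x$. First remove from $W$ each vertex that lies in more than $2d$ samples or has $\|\bm G_v-\E\bm G_v\|>\kappa$. By Chebyshev's inequality, a vertex is removed with probability at most $CL^{4k}/(\kappa^2d)$. So whp at most $q$ are removed. Next, repeatedly remove any vertex that lies in more than $\kappa d$ samples containing a previously removed vertex. Let $H$ be what is left.

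Whp the second stage removes fewer than $q$ vertices. Otherwise, stop it after $q$ removals and let $Z$ be the set of all removed vertices, so that $|Z|\leq2q$. Count the ordered pairs of distinct vertices of $Z$ inside the samples. There are more than $q\kappa d$ of them. By Lemma~\ref{lem:spec} with $f=1$, there are at most $k^2d(4q^2/n+2qd^{-1/4})$. This is impossible because $\kappa\ll1$ and $1/d\ll\kappa$. The first assertion follows.

Let $h$ be supported on $H$, and expand the square in $d^{-1}\sum_e(J_eh)^2$. The terms involving one vertex sum to $\sum_v\bm h_v^*\bm G_v\bm h_v$, which is within $\kappa\|h\|^2$ of its mean. The other terms form at most $k^2r^2$ bilinear forms, whose matrices are as in Lemma~\ref{lem:spec} with $M=L^{2k}$. Whp, simultaneously for all such $h$,
\[
\Big|\frac1d\sum_e(J_eh)^2-n\,\E(J_eh)^2\Big|\leq\big(\kappa+CL^{2k}d^{-1/4}\big)\|h\|^2 .
\]
Samples that leave $W$ have $J_eh=0$. By the pruning rule, samples that contain a removed vertex contribute at most $kL^{2k}\kappa\|h\|^2$ to the sum $d^{-1}\sum_e(J_eh)^2$. Define
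\[
\mathcal Mh=\big((d^{-1/2}J_eh)_{e\subseteq H},\ \Gamma h\big).
\]
Then~\eqref{eq:pop} and the degree bound $2d$ give, for some $\Lambda=B^C$,
\begin{equation}\label{eq:M}
\tfrac\mu2\|h\|^2\leq\|\mathcal Mh\|^2\leq\Lambda\|h\|^2 .
\end{equation}

\emph{Descent.} For $\ell\geq2$, multiply column $a$ of $\bm X_\ell$ by $\sum\hat x_{va}^2/\sum\hat x_{va}x_{va}$, where both sums run over the vertices of $H$ in mode $\ell$. Compensate in mode $1$. The numerator is at least $nB^{-C}$, since $|W\setminus H|\leq2q$ and $\kappa\ll1/L$. The denominator differs from it by at most $nL\Delta$. So all the multipliers are within $B^C\Delta$ of $1$, and the second assertion holds. From now on restrict all arrays to $H$. By construction, $\Gamma(x-\hat x)=0$.

Let $\mathcal C$ be the convex set of arrays with $\|\bm z_v-\hat{\bm x}_v\|\leq\omega$ for all $v\in H$. It contains $x$. Put
\[
F(z)=\big((d^{-1/2}(T_e(z)-Y_e))_{e\subseteq H},\ \Gamma(z-\hat x)\big),
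\]
so that $\|F(x)\|\leq\zeta\sqrt n$. Starting from $\hat x$, repeatedly replace $z$ by the projection $z^+$ of $z-\Lambda^{-1}\mathcal M^*F(z)$ onto $\mathcal C$. The projection acts on each row separately.

For $z\in\mathcal C$, integrating the derivative from $x$ to $z$ gives
\[
|T_e(z)-T_e(x)-J_e(z-x)|\leq B^C\omega\sum_{v\in e}\|\bm z_v-\bm x_v\| .
\]
By the degree bound, $\|F(z)-F(x)-\mathcal M(z-x)\|\leq B^C\omega\|z-x\|$. Projection onto $\mathcal C$ does not increase the distance to $x$. So~\eqref{eq:M} and $\omega\ll1$ imply
\[
\|z^+-x\|\leq\Big(1-\frac\mu{4\Lambda}\Big)\|z-x\|+\zeta\sqrt{n/\Lambda}\,.
\]
The third assertion holds after $B^Ct$ iterations.
\end{proof}

\paragraph{The remaining rows.}
Condition on the six batches and on the conclusion of Proposition~\ref{prop:core}. Call the later samples \emph{fresh}. The algorithm uses at most $\lceil2n\log n\rceil$ of them and ignores the rest. Choose $\lambda\ll1$, and then $\omega\ll\lambda$.

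For each $v\notin H$, scan the fresh samples in order until $r$ have been selected. \emph{Select} $e\ni v$ if its other vertices lie in $H$ and $\hat{\bm p}_{e,v}$ has distance at least $\lambda$ from the span of the vectors already selected for $v$. Call $v$ \emph{anchored} once $r$ samples have been selected.

Suppose $v$ is not yet anchored, and take a unit vector $\bm\theta$ orthogonal to the current span. By Lemma~\ref{lem:ball} and the size of $H$, at least a fraction $0.99$ of the slice has its other vertices in $H$ and $|\ip{\bm\theta}{\bm p_{e,v}}|>2\lambda$. Any such index would be selected, since $\|\hat{\bm p}_{e,v}-\bm p_{e,v}\|\leq B^C\omega\leq\lambda$. So each fresh sample is selected for $v$ with conditional probability at least $0.99/n$. By comparison with a binomial variable, $v$ is still unanchored after $2n\log n$ fresh samples with probability at most $n^{-1.9}$. Thus
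\begin{equation}\label{eq:all}
\text{whp every }v\notin H\text{ is anchored after }\lceil2n\log n\rceil\text{ fresh samples.}
\end{equation}

The vectors selected for an anchored vertex have norm at most $B^C$, and their determinant is at least $\lambda^r$ in absolute value. Their least singular value is therefore at least $\lambda^rB^{-C}$. As $\omega\ll\lambda$, the same holds, up to a factor of two, for the vectors $\bm p_{e,v}(z)$. Define $\bm z_v$ by solving $\ip{\bm p_{e,v}(z)}{\bm z_v}=Y_e$ for the $r$ selected $e$. Absorbing $\lambda$ into $B^C$, we obtain
\begin{equation}\label{eq:anchor}
\|\bm z_v-\bm x_v\|\leq B^C\Big(\zeta+\|\bm x_v\|\sum_{e\text{ selected}}\ \sum_{w\in e\setminus v}\|\bm z_w-\bm x_w\|\Big).
\end{equation}

\paragraph{Noisy data.}
Under the hypotheses of Theorem~\ref{thm:noise} there are at least $2n\log n$ fresh samples, so~\eqref{eq:all} applies. Take $t=\lceil\log_2(1/\zeta)\rceil$. For the analysis, let the sequence of fresh samples continue forever. Given the earlier selections for $v$, the next one is uniform on a set that fills at least $0.99$ of the slice. So each term $\|\bm z_w-\bm x_w\|$ in~\eqref{eq:anchor} has mean square at most $B^C\zeta^2$, by Proposition~\ref{prop:core}. Square~\eqref{eq:anchor}, sum over $v$, and use {\bf A0} and Markov's inequality. With probability at least $0.99$,
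\begin{equation}\label{eq:factors}
\|z-x\|\leq B^C\zeta\sqrt n ,
\end{equation}
where the norm now runs over all of $V$. Changing one mode at a time gives $\rms(T(z)-\bm T)\leq B^C\zeta$. This proves Theorem~\ref{thm:noise}.

\paragraph{Exact data.}
Now let $\zeta=0$. By the coupon collector's theorem, whp some slice is empty after $(1-\alpha)n\log n$ samples, which gives the lower bound on $\tau$. In particular, $m\geq\max\{\tau,B^Cn\}$ implies whp that $6dn\leq0.07m$. There are then more than $0.9n\log n+1$ fresh samples.

We claim that whp no sample used by the algorithm contains two vertices outside $H$ that are both unanchored at that point. Fix one sample position and condition on its value. Suppose it contains $v,w\notin H$. It cannot be selected for any vertex, and the other fresh samples remain independent and uniform. No sample can be selected for both $v$ and $w$. So, while neither is anchored, each of the other fresh samples is selected for one of them with conditional probability at least $1.98/n$. For both to remain unanchored, fewer than $2r$ selections must occur in $0.9n\log n$ trials. This has probability at most $n^{-1.75}$ for large $n$. There are $O(n^{3/2})$ positions, so the claim follows. An anchored vertex stays anchored, and hence the claim holds for all admissible $m$ at once.

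Every row has norm at most $n^C$ by {\bf A0}. By Proposition~\ref{prop:core} and~\eqref{eq:anchor}, all rows that are in $H$ or anchored are known to within $n^C2^{-t}$. Let $v$ be any other vertex. By the claim, every sample through $v$ has only known rows at its other vertices. We therefore know $\bm P_v$ to within $n^C2^{-t}$, and we have observed $\bm P_v\bm x_v$ exactly. By~\eqref{eq:all}, such a $v$ exists only if no samples were ignored, so $\sigma_r(\bm P_v)\geq B^{-C}\gamma_m$. Least squares recovers $\bm x_v$ to within $n^C2^{-t}/\gamma_m$ when this quantity is at most $1$. The bound on $\widehat{\bm T}=T(z)$ follows. All lists and nets have size $B^C\leq n^C$, and each step takes polynomial time.

Finally, to bound $\gamma_m$, run the selection rule on all the samples, with the true vectors $\bm p_{e,v}$, no restriction to $H$, and $\lambda=1/n$. By Lemma~\ref{lem:ball}, each sample is selected for an unanchored $v$ with probability at least $(1-CBn^{-1/k})/n=(1-o(1))/n$. So whp all vertices are anchored after $(1+\alpha)n\log n$ samples. The determinant bound then gives $\gamma_m\geq n^{-C}$. This completes the proof of Theorem~\ref{thm:main}.

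\section{Discussion and Conclusions}

For spread factors of fixed rank, the number of samples cannot be improved at all, but the other parameters can. The exponent $C$ grows with $r$, and the search over a net makes the algorithm impractical as written. The search is needed only to locate the squared columns inside a known subspace of bounded dimension, so a direct method may be able to replace it. Growing rank is a more serious obstacle. An entry of bounded precision cannot reveal many signs at once, and a gap may well reappear when $r$ is large. Our bounds also depend polynomially, through $B$, on the ratio between the largest and smallest components.

Some nondegeneracy assumption is probably necessary. Label the vertices by elements $g_v$ of a finite group, and let $T_e$ indicate whether the three labels of $e$ multiply to the identity. This tensor has bounded rank, and completing it amounts to solving random planted equations over the group. For a nonabelian simple group we know of no efficient method with far fewer than $n^{3/2}$ samples. In a spread tensor, by contrast, the squares leave only signs undetermined, and the group of signs is abelian. It would be interesting to identify exactly which tensors admit such a reduction, and to see which other gaps in tensor estimation close when the factors are continuous.

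\begin{small}

\end{small}

\appendix
\section{Two Perturbation Lemmas}

The first lemma is an elementary case of the robust uniqueness of tensor decompositions~\cite{BCV}. Both lemmas use $k\geq3$.

\begin{lemma}\label{lem:unique}
Suppose that $\|\hat x\|\leq B^C\sqrt n$ and $\rms(T(\hat x)-\bm T)\leq\xi\ll1$. Then $\|\hat x-x\|\leq B^C\xi\sqrt n$ after a rescaling of $x$.
\end{lemma}
\begin{proof}
Divide all factor matrices by $\sqrt n$, so that the rms of a tensor becomes its Frobenius norm. Write $\approx$ for equality up to an error of norm $B^C\xi$. Let the $a$th column of $\bm R$ be the tensor product of the $a$th columns of $\bm X_2,\dots,\bm X_k$. Define $\hat{\bm R}$ in the same way from $\hat x$, and $\bm R'$ from $\bm X_3,\dots,\bm X_k$. By the remark after~\eqref{eq:gram}, the singular values of $\bm X_\ell$, $\bm R$ and $\bm R'$ lie in $[B^{-C},B^C]$.

The hypothesis reads $\hat{\bm X}_1\hat{\bm R}^*\approx\bm X_1\bm R^*$. So $\hat{\bm X}_1$ and $\hat{\bm R}$ also have their singular values in such an interval. Applying the pseudoinverse of $\hat{\bm X}_1$ gives $\hat{\bm R}^*\approx\bm G\bm R^*$, where the $r\times r$ matrix $\bm G$ again has its singular values in such an interval.

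Reshape row $b$ of this relation into a matrix whose rows are indexed by mode $2$. The left side has rank one. The right side is $\bm X_2\diag(G_{b1},\dots,G_{br})\bm R'^*$. Hence all but one of the entries in row $b$ of $\bm G$ are $\approx0$. Since $\sigma_r(\bm G)\geq B^{-C}$, the remaining entries form a permutation pattern and have magnitudes in $[B^{-C},B^C]$. After relabeling, $\hat{\bm R}^*\approx\bm D\bm R^*$ with $\bm D$ diagonal, and then $\hat{\bm X}_1\bm D\approx\bm X_1$.

So the $a$th rank one terms of the two tensors agree up to $\approx$, and all of their factors have norms in $[B^{-C},B^C]$. Contracting in all modes but one shows that column $a$ of $\hat{\bm X}_\ell$ is $\approx c_{\ell a}$ times column $a$ of $\bm X_\ell$, with $B^{-C}\leq|c_{\ell a}|\leq B^C$. Substituting back gives $\prod_\ell c_{\ell a}\approx1$. Adjust $c_{1a}$ to make the product exactly $1$.
\end{proof}

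\begin{lemma}\label{lem:jac}
If the factor matrices of $\hat x$, divided by $\sqrt n$, have singular values in $[B^{-C},B^C]$, then the maps in~\eqref{eq:J} satisfy~\eqref{eq:pop}.
\end{lemma}
\begin{proof}
Let $\bm b_{\ell a}$ be column $a$ of $\hat{\bm X}_\ell/\sqrt n$, and let $\bm h_{\ell a}$ be the corresponding column of $h$. Then $n\E(J_eh)^2=\|\bm Z\|_F^2$, where
\[
\bm Z=\sum_{\ell,a}\bm b_{1a}\otimes\cdots\otimes\bm b_{\ell-1,a}\otimes\bm h_{\ell a}\otimes\bm b_{\ell+1,a}\otimes\cdots\otimes\bm b_{ka}.
\]
In each mode apply an invertible map that sends $\bm b_{\ell a}$ to the $a$th standard basis vector, and that has, together with its inverse, norm at most $B^C$. Let $\bm g_{\ell a}$ be the image of $\bm h_{\ell a}$. Consider the entry of the new tensor with $i\neq a$ in position $\ell$ and $a$ in all other positions. Because $k\geq3$, only the term $(\ell,a)$ contributes to it, and it equals $\bm g_{\ell a}(i)$. The entry $(a,\dots,a)$ equals $\sum_\ell t_{\ell a}$, where $t_{\ell a}=\bm g_{\ell a}(a)$. Therefore
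\[
\|\bm h_{\ell a}-t_{\ell a}\bm b_{\ell a}\|\leq B^C\|\bm Z\|_F,\qquad\Big|\sum_\ell t_{\ell a}\Big|\leq B^C\|\bm Z\|_F .
\]
For $\ell\geq2$ we have $(\Gamma h)_{\ell a}=\ip{\bm b_{\ell a}}{\bm h_{\ell a}}$, so $|t_{\ell a}|\leq B^C(\|\bm Z\|_F+\|\Gamma h\|)$. The second inequality gives the same bound for $t_{1a}$, and the first then gives it for $\|h\|$.
\end{proof}

\section{Random Factors}

We use the Vapnik--Chervonenkis inequality in the following form. For $n$ independent points and a fixed class of sets of bounded VC dimension, whp the fraction of the points in every set of the class is within $n^{-1/3}$ of its mean. Slabs, and the sets $\{|\bm x^*\bm Q\bm x|\leq\lambda\}$, form such classes in $\R^r$.

\medskip
\begin{proof}{\bf of Corollary~\ref{cor:smooth}.}
By Chebyshev's inequality, whp all empirical moments of order at most $8$ in each mode are within $n^{-1/3}$ of their means. This gives {\bf A0}. It also gives {\bf A1}, because $\operatorname{Var}(\bm x_v^*\bm Q\bm x_v)\geq2\sigma^4\|\bm Q\|_F^2$. For a unit vector $\bm\theta$ we have $\P(|\ip{\bm\theta}{\bm x_v}|\leq\lambda)\leq\lambda/\sigma$, and {\bf A2} follows from the VC inequality.

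Fix $v$ and $r$ distinct indices in its slice. The determinant of their vectors $\bm p_{e,v}$ is a homogeneous multilinear polynomial of degree $D=r(k-1)$ in the factor entries. Different permutations contribute different monomials, so it is nonzero and its coefficients are $\pm1$. Every such polynomial $P$ satisfies $\P(|P|\leq\lambda^D)\leq D\lambda/\sigma$. To see this, write $P=yP_1+P_2$ for a variable $y$ that occurs in $P$, condition on the other variables, and apply induction to $P_1$. Take $\lambda=n^{-kr-3}$ and a union bound over the at most $kn^{kr}$ choices. Whp all of these determinants exceed $n^{-C}$ in absolute value.

Since $k\geq3$, whp no index repeats among the first $n^{5/4}$ samples. So $\gamma_m\geq n^{-C}$ as soon as every slice has been sampled $r$ times, and $\gamma_m=0$ before that. The expansion of $\tau$ is the theorem of Erd\H os and R\'enyi~\cite{ER} on collecting $r$ copies of each coupon, applied in each mode.
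\end{proof}

\begin{proof}{\bf of Corollary~\ref{cor:gauss}.}
The plan is to apply Theorem~\ref{thm:noise} to the rows of large norm, on which the noise is relatively small. In this proof constants may depend on $\nu$. Put $R=(\log n)^{1/k}$, so that $m=ne^{CR^2}$, and split the samples into three equal parts.

Whp all row norms and noise entries are $O(\sqrt{\log n})$, and the mean of $Y_e^2$ over every slice $v$ is within $1/2$ of $\|\bm x_v\|^2+\nu^2$. The first part gives every slice more samples than any power of $\log n$. By Hoeffding's inequality, it determines every $\|\bm x_v\|^2$ to within $1$.

Let $q=\P(\|\bm x_v\|\geq R)\geq e^{-R^2}$. In each mode keep the $n'=\lfloor qn/2\rfloor$ vertices with the largest estimates. Whp they all belong to $U=\{v:\|\bm x_v\|^2\geq R^2-2\}$. By the form of the chi-square tail, $U$ has $O(n')$ vertices in each mode. Given $U$, the vectors $\bm x_v/R$ for $v\in U$ are independent and rotation invariant, with bounded moments and norm at least $1/2$. For such a vector $\bm y$ we have $\P(|\ip{\bm\theta}{\bm y}|\leq\lambda)=O(\lambda)$. Also, by compactness, $\P(|\bm y^*\bm Q\bm y|\leq\lambda)\to0$ as $\lambda\to0$, uniformly over $\|\bm Q\|_F=1$. By the VC inequality, whp \emph{every} choice of $n'$ of these vectors from one mode is $O(1)$-spread.

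The kept subtensor, divided by $R^k=\log n$, has factors $\bm x_v/R$ and noise bounded by $\zeta=O(1/\sqrt{\log n})$. If $C$ is large, the second part puts far more than $n'\log n'$ samples into it, and these are uniform and independent. By~\eqref{eq:factors}, with probability at least $0.99$ we obtain rows $\bm z_v$ within rms distance $O(\zeta)$ of the kept $\bm x_v/R$, after a bounded rescaling. Apply that rescaling to the full factor matrices.

Now fix any vertex $v$, and let $e$ be uniform among the indices through $v$ whose other vertices are kept. Put $\hat{\bm p}=\bm p_{e,v}(z)$. The matrix $\bm S=\E\hat{\bm p}\hat{\bm p}^*$ is known and has a bounded inverse. Estimate $\bm x_v$ by $R^{1-k}\bm S^{-1}$ times the average of $Y_e\hat{\bm p}$ over such indices in the third part. The mean of this estimate is
\[
R^{1-k}\bm S^{-1}\E[\hat{\bm p}\,\bm p_{e,v}^*]\,\bm x_v+R^{1-k}\bm S^{-1}\E[N_e\hat{\bm p}] .
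\]
The first term is $\bm x_v+O(\zeta\|\bm x_v\|)$. For the second, note that $U$ is independent of the noise. So whp, for every $v$, the mean of $N_e^2$ over the indices through $v$ with their other vertices in $U$ is $O(1)$. The same then holds over the kept indices, which form a constant fraction of these. By the Cauchy--Schwarz inequality, the second term is $O(R^{1-k})=O(\zeta)$.

Finally, each average uses at least $e^{R^2}$ samples whp, and the second moment of each term is at most a power of $\log n$. The sampling error is therefore negligible in mean square. All the factors are thus recovered to rms error $O(\zeta)$, and so is the tensor.
\end{proof}

\end{document}
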